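\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title[Hilbert's irreducibility theorem with the expected exponent]
{Hilbert's irreducibility theorem with the expected exponent,
number fields, and squarefree values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Starting from the recent uniform Bombieri--Lang theorem, we prove the
upper bound predicted by the logarithmic Batyrev--Manin conjecture for
integer points on every affine variety, uniformly in families. This gives
the sharp form of Hilbert's Irreducibility Theorem in $s$ parameters:
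a proper subgroup of the generic Galois group occurs for only
$O(H^{s-1+\eps})$ specialisations of height at most $H$, except in one
explicit situation, where we find the exact order of magnitude.
We also deduce that for every $n$ there are $O(B^{1+\eps})$ number fields
of degree $n$ and absolute discriminant at most $B$, and that every
squarefree integer polynomial, of any degree and in any number of
variables, takes squarefree values with the expected density.
\end{abstract}
\maketitle

\section{Introduction}
Let $f(X,\bT)\in\Z[X,T_1,\ldots,T_s]$ be irreducible and of positive degree
in $X$, with splitting field $M$ and Galois group $G$ over $\Q(\bT)$.
For $\bt\in\Z^s$ outside a hypersurface, $f(X,\bt)$ is separable and of
full degree, and its Galois group $G_\bt$ is a subgroup of $G$, determined
up to conjugacy. Hilbert's Irreducibility Theorem says that $G_\bt=G$ for
most $\bt$. To measure the exceptions, for a subgroup $K$ of $G$ put
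\[
 N_f(H;K)=\#\{\bt\in\Z^s:|\bt|\le H
 \text{ and $G_\bt$ is conjugate to $K$}\},
\]
where $|\cdot|$ is the maximum norm. There is one obvious way for this to
be large. Call a proper subgroup $K$ \emph{special} if its fixed field has
the shape
\begin{equation}\label{special}
 M^K=\Q(\bT,z),\qquad P(z)=\ell(\bT),
\end{equation}
with $P\in\Z[Z]$ and $\ell$ a linear form with coprime integer
coefficients. We show that nothing else produces an exponent above $s-1$.

\begin{theorem}\label{hit}
Let $\eps>0$ and let $K$ be a proper subgroup of $G$. If $K$ is not
special, then
\[
 N_f(H;K)\ll_{f,\eps}H^{s-1+\eps}.
\]
If $K$ is special, then $N_f(H;K)\asymp_f H^{s-1+|G/K|^{-1}}$ for large $H$.
\end{theorem}

The large sieve gives the exponent $s-1/2+\eps$ (Cohen \cite{Co}).
Castillo and Dietmann \cite{CD} improved this to $s-1+|G/K|^{-1}+\eps$, and
Theorem \ref{hit} says precisely when their exponent is the true one.
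Further progress has required restrictions on the cover; see
\cite{BCSSV} and the survey \cite{BPW}. For $X^n+T_1X^{n-1}+\ldots+T_n$,
Bhargava \cite{Bh} proved the bound $O(H^{n-1})$ conjectured by van der
Waerden. The example $X^2-T_1T_2$ shows that in general the $\eps$ cannot
be dropped.

Let $E_f(H)$ count the $\bt\in\Z^s$ with $|\bt|\le H$ for which the Galois
group of $f(X,\bt)$ differs from $G$, and $R_f(H)$ those for which
$f(X,\bt)$ is reducible.

\begin{corollary}\label{all}
If $G$ has a special subgroup, and $m$ is the least index of one, then
$E_f(H)\asymp_f H^{s-1+1/m}$ for large $H$. Otherwise
$E_f(H)\ll_{f,\eps}H^{s-1+\eps}$. The same holds for $R_f(H)$, with
intransitive special subgroups in place of special subgroups.
\end{corollary}

Theorem \ref{hit} comes from a bound for integer points on arbitrary
varieties, which is our main result. Roughly, it says that the number of
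integer points in a box is at most the square root of the complex volume
of the box. Let $U$ be an irreducible complex variety of dimension
$r\ge1$, and let $\phi:U\to\A^N$ be generically finite onto its image.
Choose a smooth birational model $\tilde U$ of $U$ on which $\phi$ is a
proper morphism. A pluricanonical form $\omega$ of weight $\nu\ge1$,
locally $g\,(dz_1\wedge\ldots\wedge dz_r)^{\otimes\nu}$, defines a measure
$|\omega|^{2/\nu}$ on $\tilde U(\C)$, locally $|g|^{2/\nu}$ times Lebesgue
measure. Let $a(U,\phi)$ be the infimum of those $a\ge0$ for which some
nonzero regular pluricanonical form on $\tilde U$ satisfies
\begin{equation}\label{volume}
 \int_{|\phi|\le H}|\omega|^{2/\nu}\ll H^{2a}\qquad(H\ge1).
\end{equation}
This does not depend on the choice of $\tilde U$.

The number $a(U,\phi)$ is a familiar one. Compactify $\tilde U$ to $Y$ by a
simple normal crossings divisor $D$, so that $\phi$ extends to
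$Y\to\PP^N$, and let $L$ be the pullback of the hyperplane at infinity.
In local coordinates one sees that \eqref{volume} forces
$\operatorname{div}\omega+\nu(D+aL)\ge0$, and that this inequality implies
\eqref{volume} up to a factor $(\log 2H)^r$; compare \cite{Sa}. So
$a(U,\phi)$ is the least $a\ge0$ for which $K_Y+D+aL$ is
pseudo-effective. This is the exponent predicted by the analogue for
integer points of the Batyrev--Manin conjecture (see \cite{BM}, \cite{CT}).

A complex point of an irreducible variety over $\Q$ will be called
\emph{generic} if it lies in no proper closed subset defined over $\Q$.
A \emph{generic fibre} is the fibre over such a point.

\begin{theorem}\label{main}
Let $\pi:U\to S$ be a dominant morphism of irreducible varieties over $\Q$
with $\dim U>\dim S$, and let $\phi:U\to\A^N$ be a morphism over $\Q$.
Suppose that on each irreducible component $U'$ of a generic fibre of
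$\pi$, the map $\phi$ is generically finite and $a(U',\phi)\le a$. Then for
every $\eps>0$ there is a proper closed subset $E$ of $U$ such that
\[
 \#\{y\in(U\setminus E)(\Q):\pi(y)=\sigma,\ \phi(y)\in\Z^N,\
 |\phi(y)|\le H\}\ll H^{a+\eps},
\]
uniformly for $\sigma\in S(\Q)$ and $H\ge1$.
\end{theorem}

Taking $S$ to be a point gives the conjectured upper bound for a single
variety. In Hilbert's theorem it shows that, once a hypersurface is
removed, the exceptions can be far fewer than $H^{s-1}$.

\begin{corollary}\label{examples}
Let $\eps>0$. The following hold for the $\bt\in\Z^s$ with $|\bt|\le H$ that
lie outside a suitable hypersurface, independent of $H$.
\begin{itemize}
\item[(i)] Let $m\ge2$, and let $g\in\Z[\bT]$ have degree $d\ge1$. If both
the affine hypersurface $g=0$ and the leading form of $g$ are nonsingular,
then $g(\bt)$ is an $m$-th power for $O(H^{\max\{0,\,s-d+d/m\}+\eps})$ of
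them.
\item[(ii)] If $K\le S_s$ contains no transposition, then
$X^s+t_1X^{s-1}+\ldots+t_s$ has Galois group $K$ for $O(H^{1+\eps})$ of them.
\end{itemize}
\end{corollary}

The hypersurface is needed, since for $K=A_s$ the total number in (ii) is
$\gg H^{s/4}$ by \cite{BBM}.

Theorem \ref{main} also allows us to count the fields themselves. Let
$F_n(B)$ be the number of isomorphism classes of number fields of degree
$n$ and absolute discriminant at most $B$. For $K\le S_n$, let $F_n(B;K)$
count those whose normal closure has Galois group conjugate to a subgroup
of $K$.

\begin{theorem}\label{fields}
For all $n\ge2$ and $\eps>0$ we have
\[
 F_n(B)\ll_{n,\eps}B^{1+\eps}.
\]
If $K$ contains no transposition, in particular if $K=A_n$, then
$F_n(B;K)\ll_{n,\eps}B^{1/2+\eps}$.
\end{theorem}

It is a well known conjecture that $F_n(B)$ grows linearly. This is known
for $n\le5$ (see \cite{DH}, \cite{Bh2}). In general, Schmidt's exponent
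$(n+2)/4$ from \cite{Sch} was lowered by Ellenberg and Venkatesh \cite{EV}
and Couveignes \cite{Cou}, and then to $O((\log n)^2)$ by Lemke Oliver and
Thorne \cite{LT}. Theorem \ref{fields} reaches the conjectured exponent.
It also proves the upper bound in Malle's conjecture \cite{Ma} for every
transitive group containing a transposition, a double transposition or a
$3$-cycle. It gives neither an asymptotic formula nor Malle's smaller
exponents for the remaining groups.

Finally, we pass from square values of a polynomial to values with a
square factor.

\begin{theorem}\label{sqfree}
Let $g\in\Z[T_1,\ldots,T_s]$ have degree $d\ge2$ and no repeated factor in
$\Q[\bT]$. Write $\rho(q)$ for the number of zeros of $g$ in $(\Z/q\Z)^s$.
Then the number of $\bt\in\Z^s$ with $|\bt|\le H$ for which $g(\bt)$ is
squarefree equals
\[
 (2H)^s\prod_p\Bigl(1-\frac{\rho(p^2)}{p^{2s}}\Bigr)
 +O_{g,\eps}(H^{s-1/d+\eps}).
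\]
\end{theorem}

This density was obtained under the $abc$ conjecture by Granville \cite{Gr}
for $s=1$, and by Poonen \cite{Po} for general $s$, with a weaker notion of
density. As far as we know, earlier unconditional results all restrict the
degree or the shape of $g$. Examples are those of Hooley \cite{Ho} for cubics
and of Greaves \cite{Gre} for binary forms of degree at most six.

All four theorems rest on the uniform Bombieri--Lang theorem of Alp\"oge et
al.\ \cite{A}, which we quote as Lemma \ref{ubl} and use as a black box.
According to \cite[Remark 2.17]{BP}, its proof is so far available only as
a Lean formalisation. We also owe the plan of the proof of Theorem
\ref{main} to Ben-Porath \cite{BP}. To count polynomials with given Galois
group, he cuts subvarieties of $\A^n/K$ into linear slices of general
type, and he reduces the loss in this step by adjoining high powers of
auxiliary variables. We show that this device gives the conjectured
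exponent on every affine variety. Section \ref{slices} does so by
averaging \eqref{volume} over all slices, and section \ref{count} deduces
Theorem \ref{main}. Sections \ref{sechit} to \ref{secsq} contain the proofs
of the other results. The link between point counting on quotient varieties
and counting fields, used in section \ref{secfields}, is due to Ellenberg and
Venkatesh \cite{EV} and Yasuda \cite{Y}.

\section{Construction of slices of general type}\label{slices}
Let $U$ be an irreducible complex variety of dimension $r\ge1$ and let
$\phi:U\to\A^N$ be generically finite. Given positive integers $h,q,k$, put
\begin{equation}\label{Phi}
 \Phi(y,u)=(\phi(y),u_1^q,\ldots,u_h^q)\qquad(y\in U,\ u\in\A^h),
\end{equation}
and let $\mathbb M$ be the affine space of $k\times(N+h)$ matrices. For
$A\in\mathbb M(\C)$ and $b\in\C^k$ consider the slice
\[
 F_{A,b}=\{(y,u)\in U\times\A^h:A\Phi(y,u)=b\}.
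\]

\begin{lemma}\label{gentype}
Suppose that $h>q\ge k\ge r$ and
\[
 a(U,\phi)+\frac{h+2}{q}<k.
\]
Then for Lebesgue almost all $(A,b)$ the slice $F_{A,b}$ is nonempty, and
all its irreducible components are of general type.
\end{lemma}

\begin{proof}
Write $V=U\times\A^h$. The differentials of $\phi$ and $\Phi$ are injective
at a general point, and $k<r+h$. Hence $(v,A)\mapsto(A,A\Phi(v))$ is a
dominant map from $V\times\mathbb M$ to $\mathbb M\times\A^k$. Its fibres
are the slices. By counting dimensions, a given dense open subset of
$V\times\mathbb M$ meets every component of almost every slice. We may
therefore replace $U$ by $\tilde U$, so that $V$ is smooth and $\Phi$ is
proper.

Choose $a$ with $a+(h+2)/q<k$ and a nonzero regular form $\omega$ of weight
$\nu$ satisfying \eqref{volume}. Put
\[
 \Omega=\omega\otimes(du_1\wedge\ldots\wedge du_h)^{\otimes\nu}.
\]
For almost all $(A,b)$ the map $A\Phi=(\psi_1,\ldots,\psi_k)$ is a submersion
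along $F=F_{A,b}$. Then $F$ is smooth, and
\[
 \Omega_F=\Omega/(d\psi_1\wedge\ldots\wedge d\psi_k)^{\otimes\nu}
\]
is a regular form of weight $\nu$ on $F$. By the first paragraph we may
assume that it is nonzero on each component.

We may also assume that $u:F\to\A^h$ is generically finite on each
component. Indeed, let $A'$ consist of the first $N$ columns of $A$. As
$k\ge r$, the map $A'\,d\phi$ is injective on a dense open subset of
$V\times\mathbb M$. At a point of this subset, a tangent vector to $F$ that
is killed by $du$ is also killed by $A'\,d\phi$, and so is zero.

Write $\|\cdot\|$ for the Euclidean norm, and introduce the weight
\[
 W=(1+\|u\|^2)^2+\|\phi\|^2(1+\|u\|^2)^{-q}.
\]
If $\|\Phi\|\le H$, then $|\phi|\le H$ and $|u|\le H^{1/q}$. Since $h>q$,
\eqref{volume} gives
\[
 \int_{\|\Phi\|\le H}W|\Omega|^{2/\nu}
 \ll H^{2a}\bigl(H^{(2h+4)/q}+H^2H^{(2h-2q)/q}\bigr)
 \ll H^{2(a+(h+2)/q)}.
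\]
The last exponent is less than $2k$, so summing over dyadic ranges yields
\begin{equation}\label{finite}
 \int_V W\,(1+\|\Phi\|^2)^{-k}\,|\Omega|^{2/\nu}<\infty.
\end{equation}
For almost every $A$, Fubini's theorem along the fibres of $A\Phi$ gives
\[
 \int_{\C^k}e^{-\|b\|^2}\int_{F_{A,b}}W|\Omega_F|^{2/\nu}\,db
 =\int_V We^{-\|A\Phi\|^2}|\Omega|^{2/\nu}.
\]
Let the entries of $A$ be independent standard complex Gaussian variables.
The mean of $e^{-\|A\Phi\|^2}$ is $(1+\|\Phi\|^2)^{-k}$, so the mean of
the right hand side is the integral \eqref{finite}. It follows that
\begin{equation}\label{slicefinite}
 \int_F W|\Omega_F|^{2/\nu}<\infty
\end{equation}
for almost all $(A,b)$.

Fix such a slice. Let $\overline F$ be a smooth compactification of one of
its components, and let $\Delta$ be a prime divisor in the boundary, with
local equation $z=0$ at a general point. Let $\mu$ be the order of
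$\Omega_F$ along $\Delta$, and let $e\ge0$ be the largest order of a pole
of $u_1,\ldots,u_h$ along $\Delta$. Recall that $|z|^{2c}$ is integrable
near $0\in\C$ only if $c>-1$.

If $e\ge1$, then $W\gg|z|^{-4e}$, and \eqref{slicefinite} gives
$\mu>\nu(2e-1)\ge e$. If $e=0$, then some coordinate of $\phi$ has a pole
along $\Delta$, because $\Phi$ is proper on $F$. In this case
$W\gg|z|^{-2}$, and \eqref{slicefinite} gives $\mu>0$.

Thus always $\mu\ge e$, and the forms
$\Omega_F,u_1\Omega_F,\ldots,u_h\Omega_F$ are regular on all of
$\overline F$. Their ratios define the generically finite map $u$, so
$\overline F$ is of general type.
\end{proof}

\section{Bounding the number of integer points on varieties}\label{count}
\begin{lemma}[Uniform Bombieri--Lang]\label{ubl}
For every $d\ge1$ there is a constant $C_d$ with the following property.
Let $N\le d$, and let $Y\subset\overline\Q^N$ be cut out by polynomials of
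degree at most $d$. Then $Y\cap\Q^N$ is covered by at most $C_d$
irreducible closed subsets of $Y$. Each of them is cut out by polynomials
of degree at most $C_d$, and is either a point or a variety of positive
dimension that is not of general type.
\end{lemma}

\begin{proof}
This is the theorem of \cite{A}, as stated in \cite[Theorem 2.16]{BP}.
\end{proof}

The next lemma is a variant of \cite[Proposition 3.6]{BP}.

\begin{lemma}\label{family}
Let $\psi:V\to S$ be a dominant morphism of irreducible varieties over
$\Q$, and suppose that all components of a generic fibre are of general
type. Then there are a proper closed subset $E\subset V$ and a constant $C$
such that every fibre of $\psi$ has at most $C$ rational points outside $E$.
\end{lemma}

\begin{proof}
Generic fibres are conjugate under $\operatorname{Aut}(\C)$, so the
hypothesis holds for all of them. After shrinking we may take $V$ and $S$
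to be affine. The fibres are then cut out by polynomials of bounded
degree. Apply Lemma \ref{ubl} to the fibre over each rational point, and
let $\mathcal Z$ be the collection of all varieties of positive dimension
that occur. It suffices to show that their union is not dense in $V$.

Suppose it is dense. The members of $\mathcal Z$ have bounded degree, so
the closure of the set of their Chow points has finitely many components.
One of these gives an irreducible family of subvarieties of fibres of
$\psi$, defined over $\overline\Q$, with two properties: it sweeps out a
dense subset of a geometric component of $V$, and the members of
$\mathcal Z$ are dense in it.

A generic member $Z$ of this family contains a generic point $v$ of $V$.
Then $v$ is a very general point of a component of the generic fibre
$\psi^{-1}(\psi(v))$. Any subvariety through a very general point of a
variety of general type is of general type, so $Z$ is of general type.
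Spreading out a resolution of $Z$ and finitely many of its pluricanonical
forms, we find that all members in a dense open part of the family are of
general type. This contradicts the density of $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $U$ is affine. Put $r=\dim U-\dim S$, and fix integers
\[
 k\ge\max\{r,a+2\},\qquad q\ge\max\{k,4,3/\eps\}.
\]
Let $h$ be the largest integer with $a+(h+2)/q<k$. Then $h+3\ge q(k-a)$,
whence
\begin{equation}\label{choice}
 h>q\qquad\text{and}\qquad k-h/q\le a+\eps.
\end{equation}
With $\Phi$ as in \eqref{Phi}, consider
\[
 \psi:U\times\A^h\times\mathbb M\to S\times\mathbb M\times\A^k,\qquad
 \psi(y,u,A)=(\pi(y),A,A\Phi(y,u)).
\]
Let $\sigma_0$ be the generic point of $S$ in the hypothesis. For almost
all $(A,b)$ the point $(\sigma_0,A,b)$ is generic. Applying Lemma
\ref{gentype} to each component of $\pi^{-1}(\sigma_0)$, we see that
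$\psi$ satisfies the assumptions of Lemma \ref{family}. So there is a
nonzero regular function $Q(y,u,A)$, defined over $\Q$, such that every
fibre of $\psi$ has $O(1)$ rational points with $Q\ne0$.

Fix an integer matrix $A$ for which $Q(y,u,A)$ does not vanish
identically. Regard $Q(y,u,A)$ as a polynomial in $u$, and let
$E\subset U$ be the zero set of one of its nonzero coefficients.

Let $\mathcal N$ be the number to be estimated. It increases with $H$, so
we may take $H$ large. For each $y$ counted by $\mathcal N$, the polynomial
$Q(y,\cdot,A)$ is nonzero and of bounded degree. It is therefore nonzero at
$\gg H^{h/q}$ of the $u\in\Z^h$ with $|u|\le H^{1/q}$, uniformly in $y$.
For all these pairs $(y,u)$, the vector $A\Phi(y,u)$ lies in $\Z^k$ and has
size $O(H)$. Since $\sigma$ is fixed, each such vector arises from $O(1)$
pairs. Hence
\[
 \mathcal N H^{h/q}\ll H^k,
\]
with a constant independent of $\sigma$, and \eqref{choice} completes the
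proof.
\end{proof}

\section{Proof of Theorem \ref{hit}}\label{sechit}
Put $m=|G/K|\ge2$, and let $\phi:U\to\A^s$ be the normalisation of $\A^s$
in $M^K$. For $\bt$ outside a hypersurface, $G_\bt$ is conjugate to a
subgroup of $K$ if and only if $\bt\in\phi(U(\Q))$. A hypersurface contains
$O(H^{s-1})$ integer points with $|\bt|\le H$, so proper closed subsets of
$U$ may be ignored. In particular we may assume that $U$ is geometrically
irreducible, since otherwise $U(\Q)$ is not dense.

By Bertini's theorem, the preimage of a general line in $\A^s$ is a smooth
irreducible affine curve $C$. Its genus and its number of points at
infinity are constant on a dense open set of lines.

\begin{lemma}\label{classify}
If $C\cong\A^1$, then \eqref{special} holds with a polynomial $P\in\Q[Z]$
of degree $m$ and a linear form $\ell$ with coprime integer coefficients.
\end{lemma}

\begin{proof}
If $s=1$, then $U$ has genus zero and a single point at infinity, which
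must be rational. So $U\cong\A^1$ over $\Q$, and $\phi$ is a polynomial.

Let $s\ge2$. Restrict the cover to a general complex plane, and let
$Y\to\PP^2$ be the resulting normal projective surface. The pullback $L$ of
a line is ample, with $L^2=m$, and it is represented by the smooth rational
curve $\overline C$. On a resolution of $Y$ we have $H^1(-L)=0$ by the
Kawamata--Viehweg theorem. So $H^1(\mathcal O)$ injects into
$H^1(\overline C,\mathcal O)=0$, and consequently $h^0(L)=m+2$.

A nondegenerate surface in $\PP^{m+1}$ has degree at least $m$, so $|L|$
maps $Y$ finitely and birationally onto a surface of degree $m$. By del
Pezzo's theorem (see \cite{EH}) the image is the Veronese surface, a smooth
rational normal scroll, or the cone over a rational normal curve. All of
these are normal, so we may identify $Y$ with its image.

As $C$ has only one point at infinity, the line at infinity pulls back to
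$mD$, where $D\cdot L=1$. The Veronese surface contains no line. On a smooth
scroll $L$ has degree one on the rulings, so it is not divisible by $m$.
Hence $Y$ is the cone and $D$ is a ruling. Then $Y\setminus D$ is an affine
plane with coordinates $z,w$, in which the functions with a pole of order
at most $m$ along $D$ are spanned by $1,z,\ldots,z^m,w$. After a linear
change of coordinates in the base, our cover of the plane is therefore
\[
 (z,w)\mapsto(P_1(z),\,w+P_2(z))
\]
for some polynomials $P_1,P_2$. Its branch locus consists of parallel lines.

The plane was general, so the branch divisor of $\phi$ consists of parallel
hyperplanes. It is nonempty and defined over $\Q$. After a substitution
from $\mathrm{GL}_s(\Z)$ it is therefore $\Sigma\times\A^{s-1}$, with
$\Sigma\subset\A^1$ finite. By purity of the branch locus, $\phi$ is
\'etale over $(\A^1\setminus\Sigma)\times\A^{s-1}$. In characteristic zero
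every finite \'etale cover of this product is pulled back from
$\A^1\setminus\Sigma$. This reduces the lemma to the case $s=1$.
\end{proof}

Suppose first that $C\not\cong\A^1$. Then $C$ has positive genus or at
least two points at infinity. In either case it carries a nonzero regular
differential with at most simple poles at infinity. The integral in
\eqref{volume} is then $O(\log 2H)$, so $a(C,\phi)=0$. Let $\pi$ be the
composite of $\phi$ with a sufficiently general linear map
$\A^s\to\A^{s-1}$ with integer coefficients. Its generic fibre is such a
curve $C$, and only $O(H^{s-1})$ fibres are relevant. By Theorem \ref{main}
each of them contributes $O(H^\eps)$ points outside a fixed proper closed
subset of $U$. Hence $N_f(H;K)\ll H^{s-1+\eps}$. In this case $K$ is not
special, because \eqref{special} implies $C\cong\A^1$.

Now suppose that $C\cong\A^1$, and take $P$ and $\ell$ from Lemma
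\ref{classify}. If $P(\Q)$ contains no integer, then
$N_f(H;K)\ll H^{s-1}$. Otherwise a substitution $Z\mapsto z_0+cZ$ gives $P$
integer coefficients, and $K$ is special.

It remains to treat special $K$. The rational $z$ with $P(z)\in\Z$ have
bounded denominators and include all integers. So
$\ell(\bt)\in P(\Q)$ for $\asymp H^{s-1+1/m}$ vectors $\bt\in\Z^s$ with
$|\bt|\le H$. By \cite[Theorem 1]{CD}, those for which $G_\bt$ is conjugate
to a proper subgroup of $K$ number $O(H^{s-1+1/(2m)+\eps})$. Thus
$N_f(H;K)\asymp H^{s-1+1/m}$. \qed

\section{Proof of Corollaries \ref{all} and \ref{examples}}\label{seccor}
Corollary \ref{all} follows by summing Theorem \ref{hit} over the proper,
respectively the intransitive, subgroups of $G$.

For Corollary \ref{examples}(i), take the smooth hypersurface
$U:y^m=g(\bT)$, with $\phi=\bT$ and the regular form
$\omega=y^{1-m}\,dT_1\wedge\ldots\wedge dT_s$. Put $c=1-1/m$. The shell
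$R\le|\bT|\le2R$ has measure
\[
 mR^{2s-2cd}\int_{1\le|\bT|\le2}|R^{-d}g(R\bT)|^{-2c}\,d\bT.
\]
As $R\to\infty$, the polynomial $R^{-d}g(R\bT)$ tends to the leading form
of $g$, which has no singular zero in the range of integration. Since
$c<1$, the integral stays bounded. Summing over dyadic $R$ gives
$a(U,\phi)\le\max\{0,s-cd\}$, and Theorem \ref{main} applies.

The following lemma will be used for (ii) and again in the next section.

\begin{lemma}\label{quotient}
Let $K\le S_n$ act on $V=(\A^n)^c$ by permuting the coordinates in each
factor. Suppose that $c=2$, or that $c=1$ and $K$ contains no
transposition. Then the square of the standard volume form on $V$ descends
to a form $\omega$ of weight $2$ that is regular on every resolution of
$V/K$.
\end{lemma}

\begin{proof}
The square is $K$-invariant. Write the eigenvalues of $\tau\in K$ on $V$ as
$e^{2\pi i\theta_j}$ with $0\le\theta_j<1$. The Reid--Tai criterion (see
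\cite{Re}) states that if $\sum_j\theta_j\ge1$ for all $\tau\ne1$, then
$V/K$ has canonical singularities and invariant pluricanonical forms are
regular on its resolutions. A cycle of length $l$ contributes $c(l-1)/2$ to
this sum, so the criterion is satisfied.
\end{proof}

The measure of a subset of $V/K$ with respect to this $\omega$ is
$|K|^{-1}$ times the Lebesgue measure of its preimage in $V$.

For (ii), take $n=s$ and $c=1$, and let $\phi:V/K\to\A^s$ send the roots
$x_1,\ldots,x_s$ to the coefficients. Every polynomial to be counted lifts
to a rational point of $V/K$. By Landau's inequality, $|\phi|\le H$ implies
$\prod_i\max\{1,|x_i|\}\ll H$, and this region of $\C^s$ has measure
$O(H^2(\log 2H)^s)$. Hence $a(V/K,\phi)\le1$, and Theorem \ref{main} applies
again. \qed

\section{Proof of Theorem \ref{fields}}\label{secfields}
Take $K=S_n$ and $c=2$ for the first assertion, and $c=1$ for the second.
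We have to show that $F_n(B;K)\ll B^{c/2+\eps}$ for large $B$.

Let $V$ be as in Lemma \ref{quotient} and put $U=V/K$. As coordinates of
$\phi:U\to\A^{cn}$ take the polynomials $e_j^{n!/j}$ for $1\le j\le n$ in
each of the $c$ blocks of variables, where $e_j$ is the $j$-th elementary
symmetric polynomial. They are homogeneous of degree $n!$, and their only
common zero is the origin. So $\phi$ is finite and
$|\phi(x)|\asymp|x|^{n!}$. Lemma \ref{quotient} now gives
$a(U,\phi)\le cn/n!$. By Theorem \ref{main} there is a proper closed subset
$E\subset U$ such that
\begin{equation}\label{upper}
 \#\{y\in(U\setminus E)(\Q):\phi(y)\in\Z^{cn},\ |\phi(y)|\ll B^{n!}\}
 \ll B^{cn+\eps}.
\end{equation}
Fix a nonzero polynomial $Q$ on $V$ that vanishes on the preimage of $E$,
and also wherever two coordinates in the first block agree.

Let $k$ be a field counted by $F_n(B;K)$. Order its embeddings
$\sigma_1,\ldots,\sigma_n$ so that the absolute Galois group of $\Q$
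permutes them through $K$, and identify $\beta\in k$ with
$(\sigma_i\beta)_i\in\C^n$. Each element of $\mathcal O_k^c\subset V(\C)$
then maps to a rational point $y$ of $U$ with $\phi(y)\in\Z^{cn}$.

By Minkowski's second theorem, $\mathcal O_k$ contains elements
$v_1,\ldots,v_n$, linearly independent over $\Q$ and hence over $\C$, with
\[
 |v_1|\cdots|v_n|\ll_n|\operatorname{disc}k|^{1/2}\le B^{1/2}.
\]
Nonzero algebraic integers satisfy $|v|\ge1$, so each $|v_i|\ll B^{1/2}$.
Consider the tuples $(\beta_1,\ldots,\beta_c)$ with
\[
 \beta_j=\sum_{i=1}^n m_{ij}v_i,\qquad m_{ij}\in\Z,\quad
 |m_{ij}|\le B/|v_i|.
\]
There are $\gg B^{cn-c/2}$ of them, and they all have size $O(B)$. As a
polynomial in the $m_{ij}$, the function $Q$ is nonzero, and its degree is
independent of $k$. Each $m_{ij}$ runs through $\gg B^{1/2}$ values. So if
$B$ is large in terms of $n$ and $\deg Q$, at least half of the tuples have
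$Q\ne0$.

Such a tuple maps to a point $y$ counted in \eqref{upper}, and its first
entry has $n$ distinct conjugates, so that $k=\Q(\beta_1)$. Thus $y$
determines $k$ up to isomorphism, and determines the tuple up to $|K|$
choices. Comparing with \eqref{upper}, we obtain
\[
 F_n(B;K)\,B^{cn-c/2}\ll B^{cn+\eps},
\]
as required. \qed

\section{Proof of Theorem \ref{sqfree}}\label{secsq}
As in all earlier work on this problem, the difficulty lies with large
square divisors.

\begin{lemma}\label{tail}
Let $g$ be as in Theorem \ref{sqfree}. The number of $\bt\in\Z^s$ with
$|\bt|\le H$ such that $z^2\mid g(\bt)$ for some integer $z>H^{1/2}$ is
$O_{g,\eps}(H^{s-1/d+\eps})$.
\end{lemma}

\begin{proof}
We may discard the $O(H^{s-1})$ zeros of $g$. After a substitution from
$\mathrm{GL}_s(\Z)$ we may assume that $T_1^d$ occurs in $g$. Each $\bt$ in
question then gives an integer point on the irreducible hypersurface
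\[
 U:\quad g(\bT)=yz^2,
\]
with $|\bt|\ll H$, $|y|\ll H^{d-1}$ and $H^{1/2}<z\ll H^d$. Put
\[
 \pi=(T_2,\ldots,T_s),\qquad \phi=(T_1^{d(d-1)},\,y^d,\,z^{d-1}),
\]
so that $|\phi|\ll H^{d(d-1)}$ at these points.

A generic fibre $U'$ of $\pi$ is a surface $g_0(x)=yz^2$, where
$g_0\in\C[x]$ is separable of degree $d$. It is smooth and irreducible,
$\phi$ is finite on it, and the Poincar\'e residue $z^{-2}dx\wedge dz$ is
regular on it. We use the form
\[
 \omega=z^{d-2}\Bigl(\frac{dx\wedge dz}{z^2}\Bigr)^{\otimes d}.
\]
The measure $|\omega|^{2/d}$ has density $|z|^{-2-4/d}$ in the coordinates
$x,z$. If $|\phi|\le H^{d(d-1)}$, then $|x|\le H$ and
$|z|^2\ge|g_0(x)|H^{1-d}$. Integrating first over $z\in\C$, we obtain
\[
 \int_{|\phi|\le H^{d(d-1)}}|\omega|^{2/d}
 \ll H^{2(d-1)/d}\int_{x\in\C,\,|x|\le H}|g_0(x)|^{-2/d}
 \ll H^{2(d-1)/d}\log 2H.
\]
So $a(U',\phi)\le1/d^2$. By Theorem \ref{main}, each of the $O(H^{s-1})$
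relevant fibres contains $O(H^{1-1/d+\eps})$ of our points outside a fixed
proper closed subset $E$ of $U$.

Let $E'$ be a component of $E$ over $\Q$; it has dimension at most $s$. If
$E'$ does not dominate $\A^s$, it accounts for $O(H^{s-1})$ vectors $\bt$.
If it dominates $\A^s$ with degree at least two, it accounts for
$O(H^{s-1/2+\eps})$, by Corollary \ref{all}. Otherwise $y$ and $z$ are given
on a dense open part of $E'$ by rational functions of $\bT$, with $yz^2=g$.

If both functions are polynomials, then $z$ is constant, as $g$ has no
repeated factor. This is incompatible with $z>H^{1/2}$ for large $H$. So
suppose that one of them is $Q_1/Q_2$, with coprime $Q_1,Q_2\in\Z[\bT]$ and
$Q_2$ of positive degree in some $T_i$. The ideal $(Q_1,Q_2)$ of $\Z[\bT]$
contains a nonzero polynomial $R$ not involving $T_i$, and
$Q_2(\bt)\mid Q_1(\bt)$ implies $Q_2(\bt)\mid R(\bt)$. We discard the
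$O(H^{s-1})$ vectors at which $R$ or the leading coefficient of $Q_2$ in
$T_i$ vanishes. Once the $t_j$ with $j\ne i$ are fixed, the divisor bound
leaves $O(H^\eps)$ values for $Q_2(\bt)$, and hence for $t_i$. So $E'$
accounts for $O(H^{s-1+\eps})$ vectors.
\end{proof}

For all large primes $p$, the polynomial $g$ has $O(p^{s-1})$ zeros modulo
$p$, of which $O(p^{s-2})$ are singular. A nonsingular zero has $p^{s-1}$
lifts to a zero modulo $p^2$, and a singular one has at most $p^s$. Hence
$\rho(z^2)\ll z^{2s-2+\eps}$ for squarefree $z$.

We detect squarefree values by the sum $\sum_{z^2\mid g(\bt)}\mu(z)$, for
$g(\bt)\ne0$. By Lemma \ref{tail} and the divisor bound, the terms with
$z>H^{1/2}$ contribute $O(H^{s-1/d+\eps})$. Including the zeros of $g$ in
the remaining terms costs $O(H^{s-1/2})$. The number in Theorem
\ref{sqfree} is therefore
\[
 \sum_{z\le H^{1/2}}\mu(z)\rho(z^2)\Bigl(\frac{2H}{z^2}+O(1)\Bigr)^s
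 +O(H^{s-1/d+\eps}).
\]
By the bound for $\rho(z^2)$, we may omit the term $O(1)$ and then extend
the sum to all $z$, with a total error of $O(H^{s-1/2+\eps})$. Since $\rho$
is multiplicative, the completed sum is the required Euler product. \qed

\end{document}
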